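# The exact threshold for strong regularization by stable noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $dX=b(t,X)\,dt+dL$, with $L$ an $\alpha$-stable process, is known to have a unique strong solution when $b$ is Hölder continuous of order greater than $1-\alpha/2$. We prove that this exponent is optimal for every $\alpha\in(0,2)$ and $d\ge2$, even for time-independent divergence-free drifts, and that the endpoint is well posed. In particular, Veretennikov's theorem on bounded drifts fails for stable noise. More precisely, we find an Osgood-type condition on the modulus of continuity that is necessary and sufficient for strong well-posedness. The same condition gives the exact threshold for Brownian equations with time-independent distributional drift.

## 1. Introduction

We study
$$X_t=x+\int_0^t b(s,X_s)\,ds+L_t,\qquad 0\le t\le1, \tag{1}$$
where $L$ is a Lévy process in $\mathbb R^d$ with $\mathbb E e^{i\xi\cdot L_t}=e^{-t\psi(\xi)}$. This is the particle equation in Zhang's Lagrangian approach to the fractal Navier–Stokes equations [Z1]. There the flow comes from a strong well-posedness theorem for Sobolev drifts [Z2], while bounded drifts are treated through weak solutions. We determine how much continuity of $b$ is needed for the noise to determine the trajectory.

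### Previous results

For Brownian noise, every bounded measurable drift gives a unique strong solution (Zvonkin [Zv], Veretennikov [V]). For $\alpha$-stable noise and $b\in C_b^\gamma$, the best known results are as follows.

* In dimension one, Tanaka, Tsuchiya and Watanabe [TTW] proved pathwise uniqueness for bounded drifts when $\alpha>1$. Athreya, Butkovsky and Mytnik [ABM] reached the negative exponents $\gamma>(1-\alpha)/2$. For $\alpha<1$ and $\gamma<1-\alpha$, even uniqueness in law can fail [TTW].
* In any dimension, Priola [P] proved pathwise uniqueness for $\alpha\ge1$ and $\gamma>1-\alpha/2$. Chen–Song–Zhang [CSZ] and Chen–Zhang–Zhao [CZZ] extended this to $\alpha<1$. The Sobolev theorem of [Z2] has the same exponent.
* Uniqueness in law holds for $\gamma>(1-\alpha)_+$ [CZZ].

To our knowledge, for $d\ge2$ pathwise uniqueness was undecided in the whole range $(1-\alpha)_+<\gamma\le1-\alpha/2$, and for bounded drifts when $\alpha>1$.

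Additive equations that are unique in law but have no strong solution were found only recently, for Brownian noise. Hess-Childs and Rowan [HR] gave, for each $\rho\in(0,1/2)$, a random construction of such a drift in $L^\infty_tC_x^{-\rho}\cap L^1_tC^0_x$. They also treat Hölder continuous noises, including fractional Brownian motion. Luo and Zhao [LZ] gave an example in $L_t^\infty L_x^d$. These drifts depend on time and are singular at $t=0$.

### Results

Until Section 7 we assume that, for some $\alpha\in(0,2)$,
$$\operatorname{Re}\psi(\xi)\ge c|\xi|^\alpha,\qquad |\psi(\xi)|\le C|\xi|^\alpha\qquad(|\xi|\ge1/2). \tag{H}$$
This covers every nondegenerate strictly $\alpha$-stable process. For symmetric $L$ it is the hypothesis of [Z1]. Throughout,
$$\beta=1-\alpha/2 .$$

A *weight* is a nonincreasing function $\ell:(0,1]\to(0,\infty)$ with $\ell(r/2)/\ell(r)\to1$ as $r\to0$. Put $\omega(r)=r^\beta\ell(r)$. Let $L^\infty C^\omega$ be the space of Borel functions with
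$$\|b\|_\omega=\|b\|_\infty+\sup_t\sup_{0<|x-y|\le1}\frac{|b(t,x)-b(t,y)|}{\omega(|x-y|)}<\infty .$$
The decisive condition is
$$\int_0^{1/2}\frac{dr}{r\,\log(1/r)\,\ell(r)^2}=\infty. \tag{O}$$

A *pair* consists of two solutions on one filtered space, driven by the same $L$. We say that *solutions split at $x$* if some pair started at $x$ almost surely agrees on no interval $[0,t]$ with $t>0$.

**Theorem 1.** Assume (H), and let $\ell$ be a weight.

**(a)** For every $b\in L^\infty C^\omega$ and every $x$, equation (1) has a weak solution, unique in law. If (O) holds, the solution is strong and pathwise unique.

**(b)** Suppose $d\ge2$ and (O) fails. There is a divergence-free $b\in L^\infty C^\omega$ such that, for every $x$, solutions split at $x$ and no strong solution exists. If $\alpha\ge1$, then $b$ can be taken time-independent.

**(c)** Suppose $d\ge2$ and $\alpha<1$. There is a time-independent divergence-free $b\in\bigcap_{\gamma<\beta}C_b^\gamma$ for which uniqueness in law holds, solutions split at $0$, and no strong solution starts at $0$.

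Condition (O) holds for $\ell=1$. For $\ell(r)=(\log\log(1/r))^\mu$ near zero, $\mu\ge0$, it holds exactly when $\mu\le1/2$.

For Brownian noise $\beta=0$, and the drifts are distributions. We use the solutions of Flandoli, Issoglio and Russo [FIR], recalled in Section 7. They exist and are unique in law. Below, $\Delta_k$ denotes the Littlewood–Paley blocks.

**Theorem 2.** Let $\psi(\xi)=|\xi|^2$. Let $\mathcal C^{0,\ell}$ be the space of time-independent distributions with $\sup_k\|\Delta_kb\|_\infty/\ell(2^{-k})<\infty$.

**(a)** If (O) holds, every $b\in\mathcal C^{0,\ell}$ gives a pathwise unique strong solution. In particular this holds for all $b\in B^0_{\infty,\infty}\supsetneq L^\infty$.

**(b)** If $d\ge2$ and (O) fails, there is a divergence-free $b\in\mathcal C^{0,\ell}$ such that, for every $x$, solutions split at $x$ and no strong solution exists.

**Corollary 3.** (i) Assume (H), $d\ge2$ and $0<\gamma\le1$. Pathwise uniqueness holds for all time-independent $b\in C_b^\gamma$ if and only if $\gamma\ge1-\alpha/2$.

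(ii) Let $d=2$, $\psi(\xi)=|\xi|^\alpha$ with $1<\alpha\le2$, and $W(s)=\sum_{k\ge1}k^\mu2^{-k(1-\alpha/2)}\cos(2^ks)$. From any initial point, the system
$$dX^1=W(X^2)\,dt+dL^1,\qquad dX^2=W(X^1)\,dt+dL^2$$
has a strong solution if and only if $\mu\le0$.

The counterexamples of Theorem 1 lie in $W^{\gamma,p}_{\rm loc}$ for all $\gamma<\beta$ and all $p$, so the exponent in [Z2] cannot be lowered either. For $\alpha<1$ we do not decide whether the exact condition (O) is also necessary within time-independent drifts.

### Method

Heuristically, noise decorrelates a shear of frequency $2^k$ in time $2^{-k\alpha}$. If the shear has amplitude $a_k2^{-k\beta}$, it acts on two nearby particles as a white-in-time strain of intensity $a_k^2$, as in the Kraichnan model [LR]. At distance $2^{-n}$, the logarithm of the distance should then grow at rate $S_n=\sum_{k\le n}a_k^2$. Particles separate from distance zero exactly when $\sum1/S_n<\infty$.

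The proofs combine Zvonkin's transformation with perturbed test functions [PSV]. For $\alpha<1$ we activate different scales successively, as in [HR]. Positive Lyapunov exponents also underlie the example of [LZ].

## 2. Preliminaries

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\Delta_0=\chi(|D|)$ and $\Delta_k=\chi(2^{-k}|D|)-\chi(2^{1-k}|D|)$ for $k\ge1$. Write $\delta_yf(x)=f(x+y)-f(x)$. Put
$$a_k=\ell(2^{-k}),\qquad S_n=\sum_{k=0}^na_k^2,\qquad n(z)=\max\{0,\lfloor\log_2(1/|z|)\rfloor\},\qquad S(z)=S_{n(z)} .$$

The sequence $a_k$ is nondecreasing and $a_{k+1}/a_k\to1$. Hence $a_l\le C_\varepsilon2^{\varepsilon(l-k)}a_k$ for $l\ge k$ and every $\varepsilon>0$. Also $a_n^2=o(S_n)$ and $S_{n+1}/S_n\to1$. It follows that
$$|z'|S(z')\le C|z|S(z)\quad(|z'|\le|z|),\qquad |z|^2S(z)\le CS_n(|z|^2+4^{-n})\quad(n\ge0). \tag{2}$$
Since $\frac n2a_{\lfloor n/2\rfloor}^2\le S_n\le(n+1)a_n^2$, Cauchy condensation gives
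$$\text{(O)}\iff\sum_n S_n^{-1}=\infty\iff\sum_ja_{2^j}^{-2}=\infty. \tag{3}$$

We often use the following *summation rule*. Suppose $0<\gamma<1$ and $\|f_k\|_\infty+2^{-k}\|\nabla f_k\|_\infty\le Ma_k2^{-k\gamma}$. Then $\sum f_k$ is bounded by $CM$ and has modulus of continuity $CMr^\gamma\ell(r)$. To see this, split the sum at $2^{-k}\approx r$.

By (H), $L$ has no Gaussian part. Let $\mathcal L$ be its generator, $\nu$ its Lévy measure and $\tilde N$ its compensated jump measure. Write $\|\cdot\|_\nu$ for the norm of $L^2(\nu(dy))$. For $r\le1$,
$$\int\Big(1\wedge\frac{|y|^2}{r^2}\Big)\nu(dy)\le Cr^{-\alpha},\qquad \mathbb P\Big(\sup_{s\le t}|L_s|\ge r\Big)\le Ctr^{-\alpha}. \tag{4}$$
Indeed, $f_r=1-e^{-|x|^2/2r^2}$ satisfies $\|\mathcal Lf_r\|_\infty\le Cr^{-\alpha}$ by Fourier inversion. Evaluate $\mathcal Lf_r(0)$ for the first bound, and use Dynkin's formula for the second.

Define $[u]=\sup_k2^{k(1+\alpha/2)}\|\Delta_ku\|_\infty/a_k$.

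**Lemma 4.** For all $x,z$, we have $\|\delta_y\delta_zu(x)\|_\nu^2\le C[u]^2|z|^2S(z)$.

*Proof.* Take $[u]=1$. Then $\nabla u$ is bounded and has modulus $Cr^{\alpha/2}\ell(r)$. For $|z|>1$, use $|\delta_y\delta_zu|\le C(1\wedge|y|)$.

Let $|z|\le1$ and $n=n(z)$. For $k\le n$, the shell $\{n(y)=k\}$ has measure at most $C2^{k\alpha}$, and on it $|\delta_y\delta_zu|\le C|z|2^{-k\alpha/2}a_k$. These shells contribute at most $C|z|^2S_n$. On the remaining set, $|\delta_y\delta_zu|\le C|y|2^{-n\alpha/2}a_n$. By (4), it contributes at most $C4^{-n}a_n^2$. ∎

**Lemma 5.** For large $k$ and bounded $f$ with spectrum in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$,
$$\sup_x|\mathbb Ef(x+L_t)|\le Ce^{-ct2^{k\alpha}}\|f\|_\infty .$$

*Proof.* We split the jumps as in [SSW, Z1]. Let $\psi_k$ be the symbol of the compensated sum of jumps of size at most $A2^{-k}$. The independent remainder of $L$ acts as a contraction on $L^\infty$.

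We have $\operatorname{Re}\psi_k\ge\operatorname{Re}\psi-2\nu(|y|>A2^{-k})$. Fix $A$ large. By (H) and (4), the function $\tilde\psi_k(\xi)=2^{-k\alpha}\psi_k(2^k\xi)$ has real part at least $c$ on $\{1/4\le|\xi|\le4\}$. By (4), each of its derivatives is bounded there uniformly in $k$. So $e^{-\tau\tilde\psi_k}$, multiplied by a smooth cutoff to this annulus, has a kernel of $L^1$ norm at most $C(1+\tau)^{d+1}e^{-c\tau}$. Take $\tau=t2^{k\alpha}$. ∎

**Lemma 6.** Let $b\in L^\infty C^\omega$. Let $b^N$ be uniformly bounded, with $\int_0^1\sup_{|x|\le R}|b^N-b|\,dt\to0$ for every $R$. Let $(X^N,X'^N)$ be pairs for $b^N$ whose initial points converge to $(x,x')$. Along a subsequence, $X'^N-X^N$ converges in law in $C([0,1])$ to $X'-X$, where $(X,X')$ is a pair for $b$ started at $(x,x')$.

*Proof.* The processes $X^N-L$ and $X'^N-L$ are uniformly Lipschitz. Hence $(X^N-L,X'^N-L,L)$ is tight in $C\times C\times D$. In a Skorokhod representation of a convergent subsequence, the solutions are bounded pathwise and converge for almost every $t$. Since $b$ is continuous in space, the equations pass to the limit. So does the independence of future increments of $L$ from the joint past. ∎

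Mollifying $b$ shows in particular that pairs exist from any two initial points.

## 3. Proof of Theorem 1(a)

We need a Schauder estimate for the modulus $\omega$. Its proof combines the commutator approach of [CZZ] with freezing along the flow, as in [CMP].

**Proposition 7.** Let $b\in L^\infty C^\omega$. There is $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $f\in L^\infty C^\omega$, there is a bounded continuous $u$ with $u(1,\cdot)=0$ and
$$\sup_t[u(t)]\le C\|f\|_\omega,\qquad\|\nabla u\|_\infty\le\varepsilon_\lambda\|f\|_\omega ,$$
for which every solution of (1) satisfies
$$du(t,X_t)=(\lambda u-f)(t,X_t)\,dt+\int\delta_yu(t,X_{t-})\,\tilde N(dt,dy). \tag{5}$$
Here $C$ is independent of $b,f,\lambda$, and $\varepsilon_\lambda\to0$ as $\lambda\to\infty$.

*Proof.* First let $b,f$ be smooth with bounded derivatives. Then
$$u(t,x)=\mathbb E\int_t^1e^{-\lambda(s-t)}f(s,X_s^{t,x})\,ds$$
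has bounded derivatives and solves $(\partial_t+\mathcal L+b\cdot\nabla-\lambda)u=-f$. The block $u_k=\Delta_ku$ solves the same equation with $f$ replaced by
$$f_k=\Delta_kf+\Delta_k(b\cdot\nabla u)-b\cdot\nabla u_k .$$
Write $\Delta_k$ as a convolution and use $|\delta_yb|\le C\|b\|_\omega a_k2^{-k\beta}(1+2^k|y|)$, and likewise for $f$. This gives
$$\|f_k\|_\infty\le Ca_k2^{-k\beta}\big(\|f\|_\omega+\|b\|_\omega\|\nabla u\|_\infty\big). \tag{6}$$
We claim that, for $\lambda$ large in terms of $\|b\|_\omega$,
$$\|u_k\|_\infty\le C\min(\lambda^{-1},2^{-k\alpha})\|f_k\|_\infty . \tag{7}$$

The bound with $\lambda^{-1}$ follows from the Feynman–Kac formula. For the other bound, let $\tau=M2^{-k\alpha}$. Then
$$|u_k(t,x)|\le|\mathbb Eu_k(t+\tau,X^{t,x}_{t+\tau})|+\tau\|f_k\|_\infty ,$$
where the first term is omitted if $t+\tau\ge1$. Let $\dot\theta_s=b(s,\theta_s)$ with $\theta_t=x$, and put
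$$D=\sup_{t\le s\le t+\tau}|X_s^{t,x}-\theta_s-(L_s-L_t)| .$$
Fix $\gamma$ with $(1-\alpha)_+<\gamma<\beta$, and let $M'\ge1$. For large $k$, outside an event of probability $CM(M')^{-\alpha}$, we have $|L_s-L_t|\le M'2^{-k}$ on $[t,t+\tau]$. In that case
$$2^kD\le C\|b\|_\omega M2^{-k(\alpha+\gamma-1)}(2^kD+M')^\gamma .$$
This forces $2^kD\le1/M'$ once $k\ge k_1(M,M',\|b\|_\omega)$. Lemma 5 and Bernstein's inequality now give
$$|\mathbb Eu_k(t+\tau,X^{t,x}_{t+\tau})|\le C\big(e^{-cM}+1/M'+M(M')^{-\alpha}\big)\|u_k\|_\infty .$$
Choose $M$ and then $M'$, independently of $b$, so that the factor is at most $1/2$. This proves (7) for $k\ge k_1$. For $k<k_1$ it suffices to take $\lambda\ge2^{k_1\alpha}$.

By (6) and (7),
$$\|\nabla u\|_\infty\le\tfrac12\varepsilon_\lambda\big(\|f\|_\omega+\|b\|_\omega\|\nabla u\|_\infty\big),\qquad \varepsilon_\lambda=C\sum_ka_k2^{k\alpha/2}\min(\lambda^{-1},2^{-k\alpha})\to0 .$$
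Both estimates follow once $\varepsilon_\lambda\|b\|_\omega\le1$.

For general $b,f$, mollify in space and time. The resulting $u^N$ are bounded in $C^{1+\gamma'}_x$ for every $\gamma'<\alpha/2$. Since $\alpha<1+\alpha/2$, (4) bounds $\mathcal Lu^N$ uniformly, and hence also $\partial_tu^N$. A subsequence therefore converges locally uniformly to a function $u$ with the stated bounds.

Apply Itô's formula to $u^N(t,X_t)$. The terms $(b-b^N)\cdot\nabla u^N$ and $f-f^N$ tend to zero in $L^1(dt)$ along the path. The stochastic integrals converge because $|\delta_yu^N|\le C(1\wedge|y|)$. This proves (5). ∎

For vector-valued $f$ we apply the proposition componentwise.

**Weak well-posedness.** Existence follows from Lemma 6. By (5),
$$\mathbb E\Big[\int_s^1e^{-\lambda(r-s)}f(r,X_r)\,dr\,\Big|\,\mathcal F_s\Big]=u(s,X_s),$$
where $u$ does not depend on the solution. Take $f=h^{-1}1_{[t,t+h]}(r)\phi(x)$ with $\phi\in C_b^1$, and let $h\to0$ along a sequence. Then $\mathbb E[\phi(X_t)|\mathcal F_s]$ is a Borel function of $X_s$ that does not depend on the solution. This determines the law of $X$.

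Since $L$ is a function of $X$, the law of $(X,L)$ is unique too. So if one solution is a measurable function of $L$, every solution is that same function of its noise. Consequently,
$$\text{if solutions split at $x$, no strong solution starts at $x$.} \tag{8}$$

**Pathwise uniqueness under (O).** Apply Proposition 7 with $f=b$, and with $\lambda$ so large that $\|\nabla u\|_\infty\le1/2$. For a pair started at $x$, put
$$Z=X'-X,\qquad V=Z+\delta_Zu(t,X).$$
Then $|V|\asymp|Z|$ and
$$dV=\lambda\,\delta_Zu(t,X)\,dt+\int\delta_y\delta_Zu(t,X_{t-})\,\tilde N(dt,dy).$$
By Lemma 4 and (2), the function $e(t)=\mathbb E|V_t|^2$ satisfies
$$e(0)=0,\qquad e'(t)\le CS_n\big(e(t)+4^{-n}\big)\quad\text{for every }n. \tag{9}$$
If $e\not\equiv0$, then for all large $n$ its first hitting times of $4^{-n}$ and $4^{1-n}$ differ by at least $c/S_n$. This contradicts (3). So $X=X'$, and the Yamada–Watanabe theorem [K] gives strong existence. ∎

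## 4. The shear fields

Let $d\ge2$ and identify $\mathbb R^2$ with the span of $e_1,e_2$. All our counterexamples take values in $\mathbb R^2$. Thus the continuous process $Z=X'-X$ stays in $\mathbb R^2$ if it starts there.

For $k\ge1$ let $\Xi_k=\{\pm2^ke_1,\pm2^ke_2\}$. For $\xi\in\Xi_k$, let $e_\xi$ be the one of $e_1,e_2$ that is perpendicular to $\xi$. Define
$$B_\xi=a_k2^{-k}\Big(\operatorname{Re}\frac1{\psi(\xi)}\Big)^{-1/2}e_\xi,\qquad b_k(x)=\sum_{\xi\in\Xi_k}B_\xi e^{i\xi\cdot x}.$$
Then $B_{-\xi}=B_\xi$ and $|B_\xi|\asymp a_k2^{-k\beta}$. Each $b_k$ is real and divergence-free. By the summation rule, every sum of distinct $b_k$ has $\|\cdot\|_\omega\le C$.

If $\xi\in\Xi_k$, $\eta\in\Xi_l$ and $\xi+\eta\ne0$, then
$$2^{(k\vee l)-1}\le|\xi+\eta|\le2^{(k\vee l)+1}. \tag{10}$$
The normalization of $B_\xi$ gives
$$\sum_{\xi\in\Xi_k}\frac{(\xi\cdot v)^2}{\psi(\xi)}(B_\xi\cdot\nabla_v)^2=2a_k^2\,\mathcal G,\qquad\mathcal G=v_2^2\partial_1^2+v_1^2\partial_2^2 . \tag{11}$$
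The same holds with $\operatorname{Re}(1/\psi)$ in place of $1/\psi$.

With $\theta$ the polar angle of $v\in\mathbb R^2\setminus\{0\}$, set
$$g(v)=\log|v|+\tfrac1{24}\cos4\theta .$$
Direct differentiation gives $\mathcal G\log|v|=\cos^22\theta$ and
$$\mathcal Gh(\theta)=\tfrac12(1+\cos^22\theta)\,h''-\sin2\theta\cos2\theta\,h' .$$
Hence $\mathcal G\cos4\theta=8-24\cos^42\theta$, and
$$\mathcal Gg=\tfrac13+\cos^22\theta\,\sin^22\theta\ge\tfrac13 . \tag{12}$$

If $dU=A\,dt+d(\text{local martingale})$, we write $\operatorname{Dr}U=A$.

## 5. Proof of Theorem 1(b) for $1\le\alpha<2$

**Proposition 8.** Suppose $\sum1/S_n<\infty$. Let $b=\sum_{k\ge k_0}b_k$, where $k_0=1$ if $\alpha>1$, and $k_0$ is sufficiently large if $\alpha=1$. There are $C,r_0>0$ such that, for every pair with $Z_0\in\mathbb R^2$ and $0<|Z_0|<r\le r_0$, the time $\sigma_r=1\wedge\inf\{t:|Z_t|=r\}$ satisfies
$$\mathbb E\sigma_r\le C\sum_{n\ge n(r)}S_n^{-1}. \tag{13}$$

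This implies the theorem. Start pairs at $(x,x+e_1/N)$ and apply Lemma 6. By the portmanteau theorem and Markov's inequality, the limiting pair satisfies
$$\mathbb P\Big(\sup_{s\le t}|Z_s|<r\Big)\le\frac Ct\sum_{n\ge n(r)}S_n^{-1}.$$
Letting $r\to0$ shows that solutions split at $x$. Now apply (8).

*Proof of Proposition 8.* We use a small parameter $\varepsilon$ and large parameters $K,\lambda$. In Steps 1–4, constants in $C$ and $O(\cdot)$ do not depend on them. The notation $o(\cdot)$ refers to $V\to0$ with these parameters fixed, uniformly in the other variables.

**Step 1: change of variables.** Put
$$p_k=\sum_{\xi\in\Xi_k}\frac{B_\xi e^{i\xi\cdot x}}{\psi(\xi)},\qquad p=\sum_{k\ge K}p_k .$$
Then $-\mathcal Lp_k=b_k$ and $[p]\le C$. Since $\alpha/2-\beta=\alpha-1\ge0$, the summation rule gives $\|\nabla p\|_\omega\le C2^{-K(\alpha-1)}$.

If $\alpha=1$, take $k_0=K$, so that $\|b\|_\infty\to0$ as $K\to\infty$. In all cases we can then choose $K$ with
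$$\|\nabla p\|_\infty+\|b\|_\infty2^{-K(\alpha-1)}+\sum_{k\ge K}a_k^22^{-k\alpha}\le\varepsilon. \tag{14}$$
It follows that $\|b\cdot\nabla p\|_\omega\le C\varepsilon$.

Let $w$ be the $\mathbb R^2$-valued function given by Proposition 7 for $f=b\cdot\nabla p$ and a large $\lambda$. Set $u=p+w$. Then $[w]\le C\varepsilon$ and $\|\nabla u\|_\infty\le C\varepsilon$. Itô's formula applies to $p$ by passing to the limit in its partial sums. Together with (5), it shows that $V=Z+\delta_Zu(t,X)$ satisfies
$$dV=\delta_Zh(t,X)\,dt+\int J\,\tilde N(dt,dy),\qquad J=\delta_y\delta_Zu(t,X_{t-}).$$
Here $h=\lambda w+\sum_{k_0\le k<K}b_k$ is Lipschitz in space.

From now on we omit left limits and write $S=S(V)$. For small $\varepsilon$, Lemma 4 gives
$$|V-Z|+|J|\le C\varepsilon|V|,\qquad\|J\|_\nu\le C|V|\sqrt S. \tag{15}$$

**Step 2: linearizing the jumps.** Let $\chi_k(v)=\chi(2^k|v|)$ and
$$M(x,v)=\sum_{k\ge K}\chi_k(v)\,(v\cdot\nabla)p_k(x).$$
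With $\delta_y$ acting on $x$, we claim that
$$\|J-\delta_yM(X,V)\|_\nu\le\big(C\sqrt\varepsilon+o(1)\big)|V|\sqrt S. \tag{16}$$
There are three errors to estimate.

* By Lemma 4, $\|\delta_y\delta_Zw\|_\nu\le C\varepsilon|V|\sqrt S$.
* Replacing $\delta_Zp$ by $\delta_Vp$ costs $\|\delta_y\delta_{V-Z}p(X+Z)\|_\nu$. By Lemma 4 and (2), this is at most $C\sqrt\varepsilon|V|\sqrt S$.
* The function $\rho_k=\delta_vp_k-\chi_k(v)(v\cdot\nabla)p_k$ satisfies
$$\|\rho_k\|_\infty+2^{-k}\|\nabla_x\rho_k\|_\infty\le Ca_k2^{-k(1+\alpha/2)}(1\wedge4^k|v|^2).$$
By (4), $\sum_k\|\delta_y\rho_k\|_\nu\le C\sum_ka_k2^{-k}(1\wedge4^k|v|^2)\le C|v|a_{n(v)}$. This is $o(|v|\sqrt{S(v)})$.

**Step 3: test functions.** Let $\tilde S$ be the convolution of $\tau\mapsto S_{\lfloor\tau/\log2\rfloor}$ with a smooth compactly supported probability density, defined for large $\tau$. Since $S_{n+1}/S_n\to1$, each derivative of $\tilde S$ is $o(\tilde S)$, and $\tilde S(-g(v))/S(v)\to1$.

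We treat two choices of $(F,m)$ at once:
$$F=g,\quad m=1;\qquad\text{or}\qquad F(v)=\int_{-g(v)}^\infty\frac{d\tau}{\tilde S(\tau)},\quad m(v)=\frac1{\tilde S(-g(v))}. \tag{17}$$
In both cases $\nabla F=m\nabla g$. By (12), for small $v$,
$$|v|^j|\nabla^jF|\le Cm\quad(1\le j\le4),\qquad\mathcal GF\ge\big(\tfrac13-o(1)\big)m .$$
Itô's formula, Taylor's formula, (15) and (16) give
$$\operatorname{Dr}F(V)=T(X,V)+\big(O(\sqrt\varepsilon)+o(1)\big)mS,\qquad T=\tfrac12\int\nabla^2F[\delta_yM,\delta_yM]\,\nu(dy). \tag{18}$$
The term containing $h$ is $o(mS)$ because $S\to\infty$. The cubic remainder is $O(\varepsilon mS)$.

For $\xi\in\Xi_k$ and $\eta\in\Xi_l$ with $k,l\ge K$, put
$$\Gamma(\xi,\eta)=\int(e^{i\xi\cdot y}-1)(e^{i\eta\cdot y}-1)\,\nu(dy).$$
Then $T=\sum_{\xi,\eta}T_{\xi\eta}(v)e^{i(\xi+\eta)\cdot x}$, where
$$T_{\xi\eta}=-\chi_k\chi_l\,\frac{(\xi\cdot v)(\eta\cdot v)\,\Gamma(\xi,\eta)}{2\psi(\xi)\psi(\eta)}\,\nabla^2F[B_\xi,B_\eta]. \tag{19}$$
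Since $\Gamma(\xi,-\xi)=2\operatorname{Re}\psi(\xi)$, identity (11) shows that the terms with $\xi+\eta=0$ add up to
$$\bar T=2\sum_{k\ge K}\chi_k^2a_k^2\,\mathcal GF\ge\big(\tfrac23-o(1)\big)mS. \tag{20}$$

**Step 4: removing the oscillating terms.** Sum over the shells $\{n(y)=j\}$ and use $0<\alpha<2$. For some $c>0$,
$$|\Gamma(\xi,\eta)|\le C\sum_{j\ge0}2^{j\alpha}(1\wedge2^{k-j})(1\wedge2^{l-j})\le C2^{(k+l)\alpha/2-c|k-l|}.$$
Therefore $|v|^j|\nabla^jT_{\xi\eta}|\le Cm\,a_ka_l2^{-c|k-l|}$ for $j\le2$. Also $T_{\xi\eta}(v)=0$ unless $k,l\le n(v)+1$. Define the real function
$$G(x,v)=\sum_{\xi+\eta\ne0}\frac{T_{\xi\eta}(v)}{\psi(\xi+\eta)}e^{i(\xi+\eta)\cdot x},\qquad\text{so that}\qquad\mathcal L_xG=\bar T-T .$$
Group the terms by $k\vee l$, and use (4), (10) and (14). This gives
$$|v|^j|\nabla_v^jG|\le C\varepsilon m\quad(j\le2),\qquad\|\delta_y\nabla_vG\|_\nu\le Cm/|v|,$$
$$|b\cdot\nabla_xG|\le Cm\|b\|_\infty\sum_{K\le k\le n(v)+1}a_k^22^{k(1-\alpha)}\le C\varepsilon mS(v).$$
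By Itô's formula,
$$\begin{aligned}\operatorname{Dr}G(X,V)={}&\mathcal L_xG+b\cdot\nabla_xG+\delta_Zh\cdot\nabla_vG+\int J\cdot\delta_y\nabla_vG\,\nu(dy)\\&+\int\big[G(X+y,V+J)-G(X+y,V)-J\cdot\nabla_vG(X+y,V)\big]\nu(dy).\end{aligned}$$
By (15), the first integral is $O(m\sqrt S)$ and the second is $O(\varepsilon mS)$. Thus
$$\operatorname{Dr}G(X,V)=\bar T-T+\big(O(\varepsilon)+o(1)\big)mS .$$
Add (18) and use (20). Fix $\varepsilon$ small, and then $r_0$ small. The process $H=F(V)+G(X,V)$ then satisfies
$$\operatorname{Dr}H\ge\tfrac12mS,\qquad|H-F(V)|\le Cm,\qquad\text{whenever }0<|Z|\le r_0. \tag{21}$$

**Step 5: the exit time.** Let $0<r'<|Z_0|$ and stop at $\sigma_r\wedge\sigma_{r'}$. The stopped local martingales are square integrable.

With the first choice in (17), $H=\log|Z|+O(1)$ is a submartingale that is bounded above uniformly in $r'$. Hence $\mathbb P(\sigma_{r'}<\sigma_r)\to0$ as $r'\to0$.

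With the second choice, $\operatorname{Dr}H\ge1/3$ after decreasing $r_0$. Moreover $|H|\le C\sum_{n\ge n(r)}S_n^{-1}$ while $0<|Z|\le r$. Optional stopping bounds $\mathbb E(\sigma_r\wedge\sigma_{r'})$ by the right side of (13). Let $r'\to0$. ∎

## 6. The case $\alpha<1$

Now transport by the large scales dominates the noise at small scales, and the bound on $b\cdot\nabla_xG$ fails. We therefore use only one band of frequencies at each time or place.

By (12), we can fix a small $\kappa\in(0,1)$ such that
$$F=e^{-\kappa g}\asymp|z|^{-\kappa}\qquad\text{satisfies}\qquad\mathcal GF\le-\tfrac\kappa4F .$$
For a smooth drift $b$, the generator of $(X,Z)$ is
$$\mathcal A=\mathcal L_x+b\cdot\nabla_x+\delta_zb\cdot\nabla_z .$$
Its linearization in $z$ is $\mathcal L_x+D_b$, where $D_b=b\cdot\nabla_x+((z\cdot\nabla)b)\cdot\nabla_z$. We have $|\delta_zb-(z\cdot\nabla)b|\le C\|b\|_{C^2}|z|^{1+\kappa}$. So if $|\nabla_zH|\le C|z|^{-1-\kappa}$, then
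$$\big|(\delta_zb-(z\cdot\nabla)b)\cdot\nabla_zH\big|\le C\|b\|_{C^2}\,1_{\{x\text{ or }x+z\,\in\,\operatorname{supp}b\}}. \tag{22}$$

Write $b_k=\nabla^\perp h_k$, where $\nabla^\perp=(-\partial_2,\partial_1)$ and $h_k$ has spectrum $\Xi_k$.

**Lemma 9.** There is $\vartheta\in(0,1/2)$ such that the following holds for all large $n$. Let $I\subset[(1-\vartheta)n,n]$ be a set of integers. Let $\phi:\mathbb R^d\to[0,1]$ be smooth with $\|\phi\|_{C^3}\le2^{\vartheta n}$, and put $\hat b=\nabla^\perp(\phi\sum_{k\in I}h_k)$. Then $\|\hat b\|_{C^2}\le4^n$. Moreover, there is a function $R(x,z)$, smooth for $z\neq0$ and vanishing for $x\notin\operatorname{supp}\phi$, with
$$|R|+|z||\nabla_zR|\le2^{-\vartheta n}F,\qquad\mathcal L_xR+D_{\hat b}(F+R)\le\Big(2^{-\vartheta n}-\frac\kappa2\phi^2\sum_{k\in I}a_k^2\Big)F .$$

*Proof.* All test functions below are homogeneous of degree $-\kappa$ in $z$, so we estimate them on $|z|=1$. Let $\Lambda=2^n$. Write $A\lesssim\Lambda^s$ if $|A|\le\Lambda^{s+C\vartheta}$ for all large $n$, with $C$ independent of $\vartheta$.

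Put $b^0=\sum_{k\in I}b_k$. With sums over $\bigcup_{k\in I}\Xi_k$,
$$D:=D_{b^0}=\sum_\xi e^{i\xi\cdot x}(B_\xi\cdot\nabla_x+D_\xi),\qquad D_\xi=i(\xi\cdot z)B_\xi\cdot\nabla_z .$$
Define the real functions
$$R_1=\sum_\xi e^{i\xi\cdot x}\frac{D_\xi F}{\psi(\xi)},\qquad R_2=\sum_{\xi+\eta\ne0}e^{i(\xi+\eta)\cdot x}\frac{(iB_\eta\cdot\xi+D_\eta)D_\xi F}{\psi(\xi)\psi(\xi+\eta)} .$$
Since $B_\xi\cdot\xi=0$, we have $D_{-\xi}D_\xi=(\xi\cdot z)^2(B_\xi\cdot\nabla_z)^2$. So (11) gives
$$\mathcal L_xR_1+DF=0,\qquad\mathcal L_xR_2+DR_1=2\sum_{k\in I}a_k^2\,\mathcal GF. \tag{23}$$

We have $|\xi||B_\eta|\lesssim\Lambda^{\alpha/2}$. By (10), every factor $1/\psi$ above is $\lesssim\Lambda^{-\alpha}$. Hence
$$R_1\lesssim\Lambda^{-\alpha/2},\qquad R_2\lesssim\Lambda^{-\alpha},\qquad DR_2\lesssim\Lambda^{-\alpha/2}.$$
A derivative in $z$ preserves these bounds, and a derivative in $x$ costs a factor $\Lambda$.

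Set $R=\phi R_1+\phi^2R_2$. By (23), the expression $\mathcal L_xR+D_{\hat b}(F+R)$ equals $2\phi^2\sum_Ia_k^2\,\mathcal GF$ plus the following errors.

* The commutators of $\mathcal L$ with $\phi$ and $\phi^2$. By (4), $\int(1\wedge|y|)\,\nu(dy)<\infty$, so $|\mathcal L(\phi f)-\phi\mathcal Lf|\le C\|\phi\|_{C^1}\|f\|_\infty$. These errors are $\lesssim\Lambda^{-\alpha/2}$.
* The terms $\phi^3DR_2+\phi(b^0\cdot\nabla\phi)(R_1+2\phi R_2)$, which are $\lesssim\Lambda^{-\alpha/2}$.
* The term $(D_{\hat b}-\phi D)(F+R)$. It is $\lesssim\Lambda^{-\beta}$, because $\hat b-\phi b^0\lesssim\Lambda^{-1-\beta}$ and $\nabla\hat b-\phi\nabla b^0\lesssim\Lambda^{-\beta}$.

Finally, $\|\hat b\|_{C^2}\lesssim\Lambda^{2-\beta}$. Taking $\vartheta$ small proves the lemma. ∎

Below we apply Itô's formula only with truncated drifts, which are smooth and Lipschitz in space. By Gronwall's inequality, $Z$ then stays in a deterministic compact subset of $\mathbb R^2\setminus\{0\}$.

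### Proof of Theorem 1(b)

Let $n_j=2^j$ and $I_j=[(1-\vartheta)n_j,n_j]\cap\mathbb Z$. Then
$$Q_j:=\sum_{k\in I_j}a_k^2\ge\vartheta n_ja_{2^{j-1}}^2 .$$
Put $\tau_j=An_j/Q_j$, where $e^{\kappa A/8}=64$. Since (O) fails, (3) gives $\sum\tau_j<\infty$. Let $t_j=\sum_{i\ge j}\tau_i$. For a large $j_*$, define
$$b(t,\cdot)=\sum_{k\in I_j}b_k\qquad\text{for }t_{j+1}<t\le t_j,\quad j\ge j_*,$$
and $b=0$ at other times. This drift is divergence-free and belongs to $L^\infty C^\omega$.

Consider the pair with drift $b1_{\{t>t_{N+1}\}}$ started at $(x,x+e_1/N)$. Let $R_j$ come from Lemma 9 with $I=I_j$ and $\phi=1$, and put $H_j=F+R_j$. Then $F/2\le H_j\le2F$. By Lemma 9 and (22), on the $j$-th time interval with $j\le N$,
$$\mathcal AH_j\le-\tfrac\kappa8Q_jH_j+C4^{n_j}.$$
So $y_j=\mathbb EF(Z_{t_j})$ satisfies
$$y_j\le4\cdot64^{-n_j}y_{j+1}+C4^{n_j}.$$
Since $y_{N+1}=F(e_1/N)\le8^{n_{N+1}}$, downward induction gives $y_j\le8^{n_j}$ for $j_*\le j\le N$.

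Let $N\to\infty$ using Lemma 6, and set $F(0)=\infty$. By lower semicontinuity, the limiting pair has $\mathbb EF(Z_{t_j})\le8^{n_j}$. Hence $Z_{t_j}\ne0$ almost surely for every $j\ge j_*$. Solutions split at $x$, and (8) applies. ∎

### Proof of Theorem 1(c)

**A hitting estimate.** For $r,t\in(0,1]$,
$$\mathbb P\Big(\inf_{t\le s\le1}|L^1_s|<r\Big)\le Cr^{1-\alpha}t^{-1/\alpha}. \tag{24}$$
By (H) and Fourier inversion, $L_s^1$ has density at most $Ct^{-1/\alpha}$ for $s\in[t,2]$. Its expected occupation time of $[-2r,2r]$ during $[t,2]$ is therefore at most $Crt^{-1/\alpha}$. By (4) and the strong Markov property, after hitting $(-r,r)$ it stays in $[-2r,2r]$ for time $cr^\alpha$ with probability at least $1/2$. This proves (24).

**The drift.** Use the weight $\ell(r)=2^{\sqrt{\log_2(1/r)}}$, so that $a_k=2^{\sqrt k}$. Fix an integer $q\ge(2+\alpha)/(1-\alpha)$, and put
$$n_j=q^{2j},\qquad t_j=2^{-q^j}=1/a_{n_j},\qquad r_j=t_j^{1/(2\alpha)} .$$
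Write $\bar x=(x_1,x_2)$. Choose smooth cutoffs $\phi_j(\bar x)$ supported in $\{r_{j+1}<|\bar x|<r_j\}$ and equal to $1$ on $\{2r_{j+1}\le|\bar x|\le r_j/2\}$, with
$$\|\phi_j\|_{C^3}\le Cr_{j+1}^{-3}=2^{O(\sqrt{n_j})}.$$
For a large $j_*$, let
$$b=\sum_{j\ge j_*}\nabla^\perp(\phi_jh_{n_j}).$$
The summation rule gives $\|b\|_\omega<\infty$. So $b\in C_b^\gamma$ for every $\gamma<\beta$, and uniqueness in law holds by part (a).

Truncate the sum at $j=N$, and start a pair at $(0,z_N)$ with $z_N=r_{N+2}e_1/2$. Let $R_j$ come from Lemma 9 with $I=\{n_j\}$ and $\phi=\phi_j$. Put $H=F+\sum_{j_*\le j\le N}R_j$. The supports of the $\phi_j$ are disjoint. Hence $F/2\le H\le2F$, and Lemma 9 and (22) give
$$\mathcal AH\le\Big(1-\frac\kappa2\sum_{j\le N}\phi_j^2t_j^{-2}\Big)F+C\sum_{j\le N}4^{n_j}1_{\{x\text{ or }x+z\,\in\,\operatorname{supp}\phi_j\}}. \tag{25}$$

**Locating the particles.** Fix $i$ with $j_*\le i\le N$. Let $\zeta\le\infty$ be the first time that one of the following conditions fails, for some $j\in[i,N]$:
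$$|L_t|\le r_j/4\quad\text{for }t\le t_j,\qquad|L_t^1|\ge3r_{j+1}\quad\text{for }t_j/2\le t\le1 .$$
By (4), (24) and the choice of $q$, we have $\mathbb P(\zeta<\infty)\le Ct_i^{1/2}$.

Let $i\le j\le N$. On $\{|\bar x|\le r_j\}$ the drift is bounded by $Ca_{n_j}2^{-\beta n_j}\le r_{j+2}/4$. As long as $t\le t_j$, $t<\zeta$, and both particles are within $r_{j+2}$ of $L_t$, they lie in $\{|\bar x|\le r_j/2\}$. Since $X-L$ and $X'-L$ are continuous, it follows that
$$|X_t-L_t|,\ |X'_t-L_t|\le r_{j+2}\qquad(t\le t_j,\ t<\zeta).$$

Call $[t_{j+1},t_j]$ stage $j$ for $j<N$, and call $[0,t_N]$ stage $N$. During stage $j$ and before $\zeta$, neither particle meets $\operatorname{supp}\phi_l$ with $j+2\le l\le N$. Also $\phi_j(X_t)=1$ for $t\ge t_j/2$. So (25) yields
$$\mathcal AH\le\Big(2-\frac\kappa4t_j^{-2}1_{\{t\ge t_j/2\}}\Big)H+C4^{n_{j+1}} .$$

**Conclusion.** Put $y_j=\mathbb E[H(X_{t_j},Z_{t_j});\,\zeta>t_j]$ and $y_{N+1}=F(z_N)\le8^{n_{N+2}}$. Apply Itô's formula with an integrating factor, stop at $\zeta$, and use $H\ge0$. This gives
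$$y_j\le e^{2-\kappa/(8t_j)}y_{j+1}+C4^{n_{j+1}} .$$
Since $t_jn_{j+2}\to0$, downward induction gives $y_j\le8^{n_{j+1}}$ when $j_*$ is large. Therefore, uniformly in $N$,
$$\mathbb P(|Z_{t_i}|<\rho)\le Ct_i^{1/2}+C\rho^\kappa8^{n_{i+1}} .$$
Apply Lemma 6 and then let $\rho\to0$. The limiting pair starts at $0$ and satisfies $\mathbb P(Z_{t_i}=0)\le Ct_i^{1/2}$ for every $i\ge j_*$. So solutions split at $0$, and (8) applies. This completes the proof of Theorem 1. ∎

## 7. Brownian noise: proof of Theorem 2

Now $\alpha=2$, $\mathcal L$ is the Laplacian, and $L$ is $\sqrt2$ times a standard Brownian motion. Write $\mathcal C^\gamma=B^\gamma_{\infty,\infty}$.

### Solutions

We have $\mathcal C^{0,\ell}\subset\mathcal C^{-\gamma}$ for every $\gamma>0$. By Bony's decomposition [BCD, Chapter 2], multiplication by a function in $\mathcal C^{1/2}$ is bounded on both $\mathcal C^{-1/4}$ and $\mathcal C^{0,\ell}$. Also $(\lambda-\mathcal L)^{-1}:\mathcal C^{-1/4}\to\mathcal C^{3/2}$ has norm $O(\lambda^{-1/8})$. For large $\lambda$, a Neumann series therefore defines
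$$\mathcal R=(\lambda-\mathcal L-b\cdot\nabla)^{-1}:\mathcal C^{-1/4}\to\mathcal C^{3/2},\qquad\|\mathcal R\|=O(\lambda^{-1/8}).$$
Set $u=\mathcal Rb$. From $(\lambda-\mathcal L)u=b+b\cdot\nabla u$ we get $\|\Delta_ku\|_\infty\le Ca_k4^{-k}$.

Following [FIR], a *solution* is a continuous adapted process $X$ such that, with $\Phi=\mathrm{id}+u$,
$$d\Phi(X)=\lambda u(X)\,dt+(I+\nabla u(X))\,dL .$$
This is an Itô equation for $\Phi(X)$ with bounded, Hölder continuous, uniformly elliptic coefficients. It has a weak solution, unique in law [SV]. The diffusion matrix is invertible, so the joint law with $L$ is unique and (8) holds. Pairs solve an Itô system with bounded continuous coefficients. Hence they exist, and have subsequential limits in law when their initial points converge [SV].

For $f\in\mathcal C^{1/2}$ and $\varphi=\mathcal Rf$,
$$d\varphi(X)=(\lambda\varphi-f)(X)\,dt+\nabla\varphi(X)\cdot dL. \tag{26}$$
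To see this, first mollify $b$. Then $\varphi\circ\Phi^{-1}$ solves the resolvent equation of $\Phi(X)$, whose coefficients and right side are bounded in $\mathcal C^{1/2}$. The classical Schauder estimate bounds it in $\mathcal C^{5/2}$. As the mollification is removed, $u$ and $\varphi$ converge in $\mathcal C^{3/2}$. So the bound and the equation persist, and Itô's formula gives (26).

Formula (26) also shows that the notion of solution does not depend on $\lambda$, because $u_{\lambda'}-u_\lambda=(\lambda-\lambda')\mathcal R_\lambda u_{\lambda'}$.

### Averaging

For a pair, $V=Z+\delta_Zu(X)$ satisfies $|V|\asymp|Z|$ and
$$dV=\lambda\,\delta_Zu(X)\,dt+J\,dL,\qquad J=\delta_Z\nabla u(X).$$
Write $n=n(V)$ and $S=S_n$. Pointwise we have only
$$|J|\le C|V|\sum_{k\le n}a_k\le C|V|\sqrt{nS}$$
for small $V$. This is weaker than Lemma 4, and we recover the loss by averaging.

Redefine the cutoffs as $\chi_k(v)=\chi(2^k|v|)\big(1-\chi(2^{k^4}|v|)\big)$. They satisfy $|v|^j|\nabla^j\chi_k|\le C_j$. They vanish unless $n(v)^{1/4}<k\le n(v)+1$, and equal $1$ for $(n(v)+2)^{1/4}\le k\le n(v)$. Put
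$$P[f](x,v)=\sum_k\chi_k(v)\nabla^2\Delta_kf(x).$$
Monotonicity of $a_k$ gives $\sum_{k\le(n+2)^{1/4}}a_k\le Cn^{-1/4}\sqrt S$, and also $a_n=o(\sqrt S)$. Apply Taylor's formula to the blocks $k\le n$, and the supremum bound to the others. This yields
$$J=P[u](X,V)Z+o(|V|\sqrt S). \tag{27}$$

**Lemma 10.** Let $\|E_{kl}\|_\infty\le Ca_ka_l$, where $E_{kl}$ has spectrum in $\{|\xi|\asymp2^{k\vee l}\}$. Let $U(v)$ satisfy $|v|^j|\nabla^jU|\le Cm(v)$ for $j\le2$, with $m$ a positive function. Then
$$G(x,v)=U(v)\sum_{k,l}\chi_k(v)\chi_l(v)\,\mathcal RE_{kl}(x)$$
satisfies, as $V\to0$,
$$G=o(m),\qquad\operatorname{Dr}G(X,V)=-U\sum_{k,l}\chi_k\chi_lE_{kl}(X)+o(mS).$$

*Proof.* We have $\|\mathcal RE_{kl}\|_{C^1}\le C\|E_{kl}\|_{\mathcal C^{-1/4}}\le Ca_ka_l2^{-(k\vee l)/4}$. Only indices $k,l>n^{1/4}$ occur, so
$$|v|^j|\nabla_v^j\nabla_x^iG|\le Cm\,2^{-n^{1/4}/8}\qquad(i\le1,\ j\le2).$$
Apply (26) and the product rule. Apart from the displayed main term, the drift is bounded by $Cm\,2^{-n^{1/4}/8}(1+|J|^2/|V|^2)$. This is $o(mS)$, since $|J|^2\le C|V|^2nS$. ∎

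We use the following consequence. Suppose $\|\Delta_kf\|_\infty\le Aa_k4^{-k}$ for large $k$, and $|v|^j|\nabla^jm|\le Cm$ for $j\le2$. In the expansion of $|P[f]|^2$, the terms with $|k-l|\le2$ add up to $O(A^2S)$. The other terms satisfy the hypothesis of Lemma 10. Hence there is $G=o(m)$ with
$$m|P[f]|^2+\operatorname{Dr}G(X,V)=\big(O(A^2)+o(1)\big)mS. \tag{28}$$

### Proof of (a)

By (27), $\operatorname{Dr}|V|^2\le C|V|^2(|P[u]|^2+S)$ for small $V$. Use (28) with $m=C|v|^2$. The process $H=|V|^2+G(X,V)$ satisfies
$$H\asymp|V|^2,\qquad\operatorname{Dr}H\le C|V|^2S(V)\qquad\text{for }|V|\le r_0 .$$
The Itô formula for $G$ remains valid when $V$ visits $0$. Indeed, each term of the series vanishes near $v=0$. The series for the derivatives used in Lemma 10 converge uniformly, and the main drift terms are dominated by the bounded quantity $C|V|^2nS$.

Start the pair at one point and stop when $|V|=r_0$. By (2), the expectation of the stopped $H$ satisfies (9), so it vanishes under (O). This proves pathwise uniqueness. Strong existence follows from the Yamada–Watanabe theorem. ∎

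### Proof of (b)

Take $b=\sum_{k\ge1}b_k$ from Section 4, and $p=\sum_{k\ge1}4^{-k}b_k$. Since $\Delta_kb=b_k$, we have $b\in\mathcal C^{0,\ell}$. Given a small $\varepsilon$, choose $\lambda$ with $\|\nabla u\|_{\mathcal C^{1/2}}\le\varepsilon$. From $-\mathcal L(u-p)=b\cdot\nabla u-\lambda u$ we get
$$\|\Delta_k(u-p)\|_\infty\le C\varepsilon a_k4^{-k}\quad\text{for large }k,$$
with $C$ independent of $\varepsilon$ and $\lambda$. By (27),
$$|J-P[p]V|\le C|V|\big(\varepsilon|P[p]|+|P[u-p]|+o(\sqrt S)\big).$$
For either choice of $(F,m)$ in (17), Itô's formula and Young's inequality give
$$\operatorname{Dr}F(V)\ge T-Cm\big(\varepsilon|P[p]|^2+\varepsilon^{-1}|P[u-p]|^2\big)-o(mS),$$
where $T=\nabla^2F:(P[p]V)(P[p]V)^{\mathsf T}$.

The function $T$ has the expansion (19), with the new cutoffs and $\Gamma(\xi,\eta)=-2\xi\cdot\eta$. As in (20), its terms with $\xi+\eta=0$ add up to at least $(\frac23-o(1))mS$. By (10), its remaining terms are removed by Lemma 10, applied with the finitely many functions $U=v_iv_j\,\partial_{i'}\partial_{j'}F$. By (28), further correctors replace the two quadratic errors by $(O(\varepsilon)+o(1))mS$.

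We obtain $G=o(m)$ with
$$\operatorname{Dr}\big(F(V)+G(X,V)\big)\ge\big(\tfrac23-C\varepsilon-o(1)\big)mS .$$
For small $\varepsilon$ this is (21). Step 5 of Section 5 gives (13). The argument following Proposition 8 then shows that solutions split at every point, and that no strong solution exists. ∎

**Proof of Corollary 3.** The positive assertions follow from Theorems 1(a) and 2(a) with $\ell=1$. For $\mu>0$, condition (O) fails for $\ell(r)=\frac12\max\{1,\log_2(1/r)\}^\mu$. With this weight, Theorem 1(b), together with Theorem 1(c), gives the negative part of (i). With the same weight, the drift in (ii) is exactly $\sum_{k\ge1}b_k$. So Proposition 8 and the proof of Theorem 2(b) give the negative part of (ii). ∎
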